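\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\topp}{top}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\lp}{lp}

\title{\Large A quasi-polynomial approximation scheme for\\ odd cycle transversal in embedded graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
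\maketitle

\begin{abstract}
We give a deterministic quasi-polynomial time approximation scheme for minimum weight odd cycle transversal in planar graphs, and more generally in signed graphs of bounded genus. In particular, the problem is not APX-hard on these graphs unless all of NP can be solved in quasi-polynomial time. The best ratio we know of from earlier work is $2.4$, for planar graphs and in polynomial time. We round a Sherali--Adams solution without loss on a double cover of the graph, and we project the result back along a random decomposition whose radii are heavy-tailed.
\end{abstract}

\section{Introduction}
\subsection{Contribution}

In the \textsc{Odd Cycle Transversal} problem (OCT) we are given a graph $G$ with weights $w:V(G)\to\Q_{\ge0}$, and we look for a set of vertices of minimum weight whose deletion makes $G$ bipartite. OCT is NP-hard on planar graphs~\cite{CNR89}. Many NP-hard deletion problems have approximation schemes on planar graphs, for instance vertex cover~\cite{Baker94} and feedback vertex set~\cite{DH05,CCKMM16}. OCT has been an exception. Goemans and Williamson~\cite{GW98} gave the first constant factor approximation, and Berman and Yaroslavtsev~\cite{BY12} brought the ratio to $2.4$. To the best of our knowledge it has remained open whether planar OCT is APX-hard or can be approximated arbitrarily well. Our main result is an approximation scheme.

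\begin{theorem}\label{thm:main}
Let $g\in\Z_{\ge0}$ be fixed. There is a deterministic algorithm that, given $\eps\in(0,1)$ and an $n$-vertex graph $G$ of Euler genus at most $g$ with weights $w:V(G)\to\Q_{\ge0}$, finds an odd cycle transversal of weight at most $1+\eps$ times the optimum. Its running time is
\[
n^{(\log n)^{O(1/\eps^2)}}
\]
times a polynomial in the encoding length of $w$. The same holds for signed graphs.
\end{theorem}

There is no restriction on the weights, the degrees or the number of odd faces. The running time is quasi-polynomial for each fixed $\eps$, so we do not obtain a polynomial-time approximation scheme. We do settle the question of APX-hardness, under a standard assumption.

\begin{corollary}
Unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$, weighted OCT is not APX-hard on planar graphs, or on graphs of any fixed Euler genus.
\end{corollary}

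The algorithm rounds a generic linear program, and the analysis bounds its integrality gap. Let $\opt(G,w)$ be the minimum weight of an odd cycle transversal. Let $\lp_\Lambda(G,w)$ be the value of the Sherali--Adams relaxation with sets of size $\Lambda$, defined in Section~\ref{sec:lp}.

\begin{theorem}\label{thm:gap}
Let $g\in\Z_{\ge0}$ be fixed. For every $\eps\in(0,1)$ and $n\ge4$ there is $\Lambda=(\log n)^{O(1/\eps^2)}$ such that $\opt(G,w)\le(1+\eps)\lp_\Lambda(G,w)$ for every $n$-vertex signed graph $G$ of Euler genus at most $g$ and all $w:V(G)\to\Q_{\ge0}$.
\end{theorem}

Our work is motivated in part by a recent algorithm of Fiorini, Kober and McFarland~\cite{FKM26} for maximum weight independent set in embedded graphs with few vertex-disjoint odd faces. They move the problem to a double cover, the \emph{derived graph}. There they do not require the solution to be symmetric under exchanging the two sheets. Once a homology class has been guessed, an optimal asymmetric solution can be computed, and it projects to an optimal solution in the original graph.

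Our algorithm has a similar outline: guess a little, solve on the derived graph without symmetry, and project. When the number of odd faces is unbounded there are too many homology classes to guess, and no exact projection can be expected. We instead guess the colors of a polylogarithmic number of vertices at a time, and we project one small piece of the graph at a time. The work lies in showing that the projections of different pieces almost agree.

\subsection{Related work}

On general graphs, OCT has an $O(\sqrt{\log n})$-approximation by the methods of Agarwal, Charikar, Makarychev and Makarychev~\cite{ACMM05}. A recent preprint~\cite{OpenAI26} shows that every constant ratio is NP-hard to achieve for the edge deletion version, which reduces to weighted OCT. On planar graphs the edge deletion version is a $T$-join problem in the dual, and so it is solvable in polynomial time~\cite{Hadlock75}. Vertex deletion is harder because a single vertex can join many odd faces.

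The approximation algorithms for planar OCT are primal-dual algorithms for the covering relaxation with one constraint per odd cycle. Goemans and Williamson~\cite{GW98} proved a ratio of $3$ and stated a ratio of $9/4$ for a refinement. Berman and Yaroslavtsev~\cite{BY12} corrected the latter to $18/7$ and then obtained $2.4$. Fiorini, Hardy, Reed and Vetta~\cite{FHRV07} proved approximate min-max relations for odd cycles in planar graphs. Much more is known when the parameter is the solution size. The problem is then fixed-parameter tractable~\cite{RSV04}, and on planar graphs it has a subexponential algorithm~\cite{LSW12} and a deterministic polynomial kernel~\cite{JPvL21}.

The usual routes to an approximation scheme do not apply directly. Layering~\cite{Baker94} loses a fraction of the total weight, which may far exceed the optimum. Bidimensionality~\cite{DH05} needs large grids to force large solutions, but grids are bipartite.

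Several of our tools come from earlier work. Double covers were used for systems with two variables per constraint by Nemhauser and Trotter~\cite{NT74} and by Hochbaum, Megiddo, Naor and Tamir~\cite{HMNT93}, and rounding with a single random threshold is folklore. Sampling a Sherali--Adams solution along a tree-decomposition appears in~\cite{CKR10,GTW13}. Portals on shortest path separators appear in~\cite{AGKKW98,Thorup04}. The closest work in method is the quasi-polynomial $(2+\eps)$-approximation for planar sparsest cut of Cohen-Addad, Gupta, Klein and Li~\cite{CGKL21}, which combines portals with a lifted linear program. Charging the event that a random ball cuts a vertex to the event that it contains the vertex goes back to Bartal~\cite{Bartal96}, and was applied to neighborhoods of paths in~\cite{AGGNT19}. Radii that are random on a logarithmic scale were used by Filtser~\cite{Filtser19} for Steiner point removal. We believe that the way we combine such radii with conditioning, and our treatment of vertices of large degree, are new.

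\subsection{Extensions}

Our decomposition has logarithmic depth, and this is the only reason why the number of guessed colors grows with $n$. We expect that it can be avoided.

\begin{conjecture}
Weighted OCT has a polynomial-time approximation scheme on planar graphs.
\end{conjecture}

We use the embedding in only two places: to find a tree-decomposition whose bags consist of few shortest paths, and to know that minors of the graph are sparse. The second fact holds in every proper minor-closed class.

\begin{question}
Does Theorem~\ref{thm:main} hold for every proper minor-closed class?
\end{question}

\section{Algorithm overview}

An odd cycle transversal is the set of zeros of a labeling $x:V(G)\to\{-1,0,1\}$ whose nonzero labels form a proper coloring. The relaxation provides a distribution on such labelings for every small set of vertices, and these distributions agree on intersections. Let $d(v)$ be the probability that $v$ has label $0$. It suffices to solve the following problem.

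\begin{problem}\label{prob:round}
Given a solution of the relaxation, find a random odd cycle transversal that contains each vertex $v$ with probability at most $(1+O(\eps))d(v)$.
\end{problem}

We regard $d(v)$ as the length of $v$. The color of one end of a path of length $\rho$ predicts the color of the other end, with error probability at most $\rho$. In Section~\ref{sec:pre} we remove vertices of small total weight so that the graph has a tree-decomposition of logarithmic height in which each bag consists of a bounded number of paths of length at most $1/\eps$.

In Section~\ref{sec:derived} we round on the derived graph, after conditioning on the labels of a few vertices. This preserves every marginal. A connected set of small diameter lifts to two disjoint copies, so we can label it by reading off one of them.

In Section~\ref{sec:pieces} we partition the graph into such sets, which we call \emph{pieces}. We go down the tree-decomposition, remove a tube of random radius $\rho$ around each bag, and slice the tube into pieces. We condition on the labels of closely spaced \emph{portals} in the bag. A vertex next to the tube is then predicted with error $O(\rho)$, and we delete it if the prediction fails. If $\rho$ were uniform on an interval, a vertex $v$ would be next to the tube with probability about $d(v)/\rho$. The loss would be of order $d(v)$, which gives only a constant ratio. We therefore draw $\rho$ from a Pareto distribution with exponent $\eps^2$. A tube that reaches a vertex is then very likely to extend far beyond it, and the total loss drops to $O(\eps)d(v)$.

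Vertices of large degree need one more idea. Such a vertex may have many neighbors in a tube. Each neighbor is unlikely to be mispredicted, yet it may be likely that one of them is. We therefore discard the rounding in every piece whose nearby portals agree, and color that piece consistently with them. This handles vertices that are adjacent to few parts of the tube. By sparsity, the other vertices can be handled by conditioning on a few more labels. The analysis is in Section~\ref{sec:final}, where we also remove the randomness.

\section{Preliminaries}

\subsection{Definitions}

Input graphs are simple. Constants hidden in $O(\cdot)$ may depend on $g$ and on nothing else. A \emph{tree-decomposition} of $G$ is a tree with a bag $B_t\subseteq V(G)$ for each node $t$, such that each edge of $G$ lies in a bag and the nodes whose bags contain a given vertex form a nonempty subtree. If $t$ lies on the path between nodes $s$ and $s'$, then every path of $G$ from $B_s$ to $B_{s'}$ meets $B_t$.

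Our tree-decompositions are rooted. Every node counts as its own ancestor and descendant. The \emph{height} is the largest number of ancestors of a node. We write $\topp(v)$ for the highest node whose bag contains $v$.

\subsection{Signed graphs}

A \emph{signed graph} is a graph $G$ with signs $\gamma:E(G)\to\{-1,1\}$. The sign $\gamma(Q)$ of a walk $Q$ is the product of the signs of its edges, and a closed walk is \emph{odd} if its sign is $-1$. In an ordinary graph every edge has sign $-1$.

A \emph{labeling} of $S\subseteq V(G)$ is a map $x:S\to\{-1,0,1\}$. It is \emph{valid} if $x(u)x(v)\ne-\gamma(uv)$ for every edge $uv$ with both ends in $S$. A \emph{coloring} is a valid labeling without zeros. A signed graph has a coloring if and only if it has no odd cycle. Hence the odd cycle transversals of $G$ are exactly the zero sets of the valid labelings of $V(G)$.

\subsection{Surfaces and tree-decompositions}

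Graphs of Euler genus at most $g$ form a minor-closed class, and a cellular embedding of a connected one can be found in polynomial time~\cite{Mohar99}. By Euler's formula there is a constant $\delta=\delta(g)$ such that each of them has a vertex of degree at most $\delta$. By repeatedly removing such a vertex, we can orient any of them so that all out-degrees are at most $\delta$.

The following lemma is standard, see~\cite{Eppstein00,DMW17}. We include the proof because we need it for arbitrary spanning trees. A \emph{root path} of a rooted tree is a path that starts at the root. Let $\kappa:=6(2g+3)$.

\begin{lemma}\label{lem:td}
Let $G$ be a connected $n$-vertex graph of Euler genus at most $g$ with a rooted spanning tree $T$. In polynomial time we can find a tree-decomposition of $G$ of height $O(\log n)$ in which each bag is the vertex set of a union of at most $\kappa$ root paths of $T$.
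\end{lemma}

\begin{proof}
Take a cellular embedding and add edges, allowing loops and parallel edges, until each facial walk has length at most three. Let $T^*$ be a spanning tree of the dual that uses no dual of an edge of $T$. By Euler's formula, the set $F$ of edges that are in neither tree has size at most $g$. To each face assign the root paths that end at its corners or at an end of an edge of $F$. These are at most $2g+3$ paths.

This is a tree-decomposition on $T^*$. Every edge lies on a face. Let $v$ be a vertex and let $T_v$ be the subtree of $T$ below it. If $v$ is the root, or if $T_v$ contains an end of an edge of $F$, then $v$ is in every bag. Otherwise $v$ is in the bags of the faces incident with $T_v$. Walk around $T_v$, from one side of the parent edge of $v$ to the other. This visits all of those faces and crosses only edges whose duals are in $T^*$. So the faces form a subtree of $T^*$.

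Bodlaender~\cite{Bod88} showed that an $N$-vertex graph of treewidth $k$ has a tree-decomposition of width at most $3k+2$ and height $O(\log N)$, which for fixed $k$ can be found in polynomial time. Apply this to the tree $T^*$, and replace each of the at most six nodes in a new bag by its old bag.
\end{proof}

\subsection{The relaxation}\label{sec:lp}

Let $\Lambda\ge3$. A solution of the Sherali--Adams relaxation~\cite{SA90} consists of a probability distribution $\mu_S$ on the valid labelings of $S$, for each $S\subseteq V(G)$ with $|S|\le\Lambda$. We require that $\mu_S$ is the marginal of $\mu_{S'}$ whenever $S\subseteq S'$. An event that involves at most $\Lambda$ vertices therefore has a well-defined probability $\Pr_\mu$. We put
\[
d(v):=\Pr\nolimits_\mu[x(v)=0],
\]
and $\lp_\Lambda(G,w)$ is the minimum of $\sum_vw(v)d(v)$. This linear program has size $n^{O(\Lambda)}$. Every valid labeling of $V(G)$ gives a solution, so $\lp_\Lambda(G,w)\le\opt(G,w)$.

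The \emph{length} of a walk is the sum of $d$ over its vertices, with multiplicity and including both ends.

\begin{lemma}\label{lem:walk}
For every walk $Q=v_0v_1\dots v_m$ we have
\[
\Pr\nolimits_\mu[x(v_0)x(v_m)=-\gamma(Q)]\le\sum_{0<i<m}d(v_i).
\]
In particular, if $Q$ is closed and odd, then $\sum_{0\le i<m}d(v_i)\ge1$.
\end{lemma}

\begin{proof}
Let $A_i$ be the event $x(v_0)x(v_i)=-\gamma(v_0\dots v_i)$. The events $A_0$ and $A_1$ have probability zero. For $i\ge2$, consider a valid labeling of $\{v_0,v_{i-1},v_i\}$. If $A_i$ holds and $x(v_{i-1})\ne0$, then $x(v_{i-1})=\gamma(v_{i-1}v_i)x(v_i)$, so $A_{i-1}$ holds. Hence $\Pr_\mu[A_i]\le\Pr_\mu[A_{i-1}]+d(v_{i-1})$, and the first claim follows. For an odd closed walk, $A_m$ is the event $x(v_0)\ne0$.
\end{proof}

\section{Preprocessing}\label{sec:pre}

From now on $1/\eps$ is an integer with $1/\eps\ge4$, and $\mu$ is a fixed solution of the relaxation. The value of $\Lambda$ is determined in Lemma~\ref{lem:size}. Let $h=O(\log n)$, with $h\ge2$, be an integer upper bound on the height in Lemma~\ref{lem:td}.

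\subsection{Standard assumptions}

Given numbers $r(v)$, we associate with each vertex the closed interval $I(v):=[r(v)-d(v),r(v)]$. A path $v_1\dots v_m$ is \emph{vertical} if $r(v_{i+1})=r(v_i)+d(v_{i+1})$ for all $i<m$. The intervals of a vertical path thus follow one another without gaps or overlaps.

\begin{definition}
An induced subgraph $H$ of $G$, with numbers $r(v)$ and a tree-decomposition $(B_t)$, satisfies the \emph{standard assumptions} if
\begin{enumerate}
\item $d(v)<1-\eps$ and $I(v)\subseteq[0,1/\eps]$ for every vertex $v$ of $H$,
\item $I(u)\cap I(v)\ne\emptyset$ for every edge $uv$ of $H$, and
\item the height is at most $h$, and each bag is partitioned into at most $\kappa$ vertical paths.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:standard}
In polynomial time we can find a set $D\subseteq V(G)$ with
\[
w(D)\le(1+2\eps)\sum_{v\in D}w(v)d(v)+\eps\sum_{v\in V(G)}w(v)d(v),
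\]
and write $G-D$ as a disjoint union of graphs that satisfy the standard assumptions.
\end{lemma}

\begin{proof}
First put into $D$ all vertices with $d(v)\ge1-\eps$. The first term pays for them. Treat each component of the remaining graph separately. Choose a root, let $r(v)$ be the least length of a path from the root to $v$, and let $T$ be a shortest path tree. For an edge $uv$ we have $r(v)-d(v)\le r(u)$ and $r(u)-d(u)\le r(v)$, so $I(u)$ and $I(v)$ intersect. Apply Lemma~\ref{lem:td} to $T$. A union of $\kappa$ root paths can be partitioned into at most $\kappa$ vertical paths.

Choose $\varphi\in[0,1/\eps)$ uniformly, and add $v$ to $D$ if $I(v)$ contains a point of $\varphi+\eps^{-1}\Z$. This has probability at most $\eps d(v)$. There are $O(n)$ different outcomes, and we take the cheapest. The second term pays for it.

For each interval between consecutive points of $\varphi+\eps^{-1}\Z$, take the subgraph induced by the remaining vertices $v$ with $I(v)$ inside it. No edge joins two of these subgraphs, and each vertical path meets each of them in a subpath. Restrict the bags to each subgraph and translate $r$.
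\end{proof}

Until the proof of the main theorems we fix one such graph $H$. All walks and distances are taken in $H$. Let $\dist(A,v)$ be the least length of a path from a set or vertex $A$ to $v$, so that $\dist(v,v)=d(v)$. Let
\[
\dist^\circ(A,v):=\dist(A,v)-d(v)
\]
be the same quantity with the last vertex not counted. We will often use the following consequence of the second assumption.
\begin{equation}\label{eq:interval}
\text{The intervals of a walk of length $\ell$ form an interval of length at most $\ell$.}
\end{equation}

\subsection{Local walks}

A walk is \emph{local} if its length is at most $\eps/2$ after we leave out one of its two ends.

\begin{lemma}\label{lem:local}
Two local walks with the same ends have the same sign.
\end{lemma}

\begin{proof}
Together they form a closed walk. Counting each of the two common ends once, its length is at most $\eps/2+\eps/2+\max_vd(v)<1$. By Lemma~\ref{lem:walk} it is not odd.
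\end{proof}

If $u$ and $v$ are joined by a local walk, we write $\gamma(u,v)$ for its sign. Thus $\gamma(u,v)=\gamma(u,u')\gamma(u',v)$ whenever a local walk from $u$ to $v$ passes through $u'$. A label $a$ at $u$ and a label $b$ at $v$ \emph{clash} if $ab=-\gamma(u,v)$. Lemma~\ref{lem:walk} bounds the probability of a clash by the length of the interior of any local walk from $u$ to $v$.

\section{The derived graph}\label{sec:derived}

The \emph{derived graph} $\tilde H$ has vertex set $V(H)\times\{-1,1\}$. For each edge $uv$ of $H$ and each $s\in\{-1,1\}$ it has an edge between $(u,s)$ and $(v,s\gamma(uv))$. A labeling $x$ of $H$ lifts to the labeling $(v,s)\mapsto s\,x(v)$ of $\tilde H$. It is valid if and only if no edge of $\tilde H$ has labels $1$ and $-1$ at its ends.

A lifted labeling changes sign when the two copies of each vertex are exchanged. As in~\cite{FKM26}, we give up this symmetry. In return we can round without any loss.

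Let $|S|\le\Lambda-2$, and let $\sigma$ be a labeling of $S$ with $\mu_S(\sigma)>0$. Put
\[
p(v,s):=\Pr\nolimits_\mu\bigl[\,s\,x(v)=1\bigm|x|_S=\sigma\,\bigr].
\]
For $\theta\in(0,1)$ define a labeling of $\tilde H$ by
\[
L(v,s):=\begin{cases}1&\text{if }\theta<p(v,s),\\-1&\text{if }\theta>1-p(v,-s),\\0&\text{otherwise.}\end{cases}
\]
The first two cases exclude each other because $p(v,s)+p(v,-s)\le1$. Each vertex $v$ of $H$ now has two \emph{proposals}, namely $x^s(v):=s\,L(v,s)$ for $s\in\{-1,1\}$.

\begin{lemma}\label{lem:threshold}
Let $\theta$ be uniform in $(0,1)$.
\begin{enumerate}
\item Each proposal $x^s(v)$ is distributed as $x(v)$ conditioned on $x|_S=\sigma$. If $v\in S$, both proposals equal $\sigma(v)$.
\item For every edge $uv$ and every $s$ we have $x^s(u)\,x^{s\gamma(uv)}(v)\ne-\gamma(uv)$.
\item If $\chi$ is a coloring of $K\subseteq V(H)$, then $u\mapsto x^{\chi(u)}(u)$ is a valid labeling of $K$.
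\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from the definition. For the second, let $s'=s\gamma(uv)$. We must show that $L(u,s)L(v,s')\ne-1$. By symmetry, suppose that $L(u,s)=1$ and $L(v,s')=-1$. Then $p(u,s)+p(v,-s')>1$. But no valid labeling has both $s\,x(u)=1$ and $s'x(v)=-1$, and $\mu_{S\cup\{u,v\}}$ is supported on valid labelings. This is a contradiction. The third item follows from the second, since $\chi(v)=\chi(u)\gamma(uv)$ on the edges of $K$.
\end{proof}

\section{Reducing to small pieces}\label{sec:pieces}

This section describes a random structure on $H$ that involves no labels. Let
\[
\beta:=\eps^2,\qquad\rho_{\max}:=\frac{\eps^2}{100\kappa},\qquad\rho_{\min}:=\rho_{\max}\,h^{-1/\beta}.
\]
For each node $t$ independently, choose a radius $\rho_t\in[\rho_{\min},\rho_{\max}]$ with density
\[
f(y)=\frac{\beta\,\rho_{\min}^{\beta}\,y^{-1-\beta}}{1-1/h}.
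\]
Put $z_t:=\rho_t/\eps$, and choose $\varphi_t\in[0,z_t)$ uniformly. The \emph{grid} of $t$ is $\varphi_t+z_t\Z$. With probability one it contains no end of an interval $I(v)$, and we assume this. We also put $R_t:=(2\kappa+5)z_t$. Note that
\[
\rho_t\le z_t/4\qquad\text{and}\qquad7R_t\le\eps/2.
\]
Every walk whose sign we use below has length at most $7R_t$ for some $t$, apart from one end. So all of these walks are local.

\subsection{Tubes and pieces}

The \emph{tube} of $t$ is $U_t:=\{u\in V(H):\dist(B_t,u)\le\rho_t\}$. Every $u\in U_t$ has $d(u)\le\rho_t$.

We process the nodes from the root down. A vertex $v$ is \emph{alive} at $t$ if $\topp(v)$ is a descendant of $t$ and $v$ was not settled at a proper ancestor of $t$. We classify the vertices $v$ that are alive at $t$ as follows.
\begin{itemize}
\item $v$ is \emph{captured} at $t$ if $v\in U_t$ and $I(v)$ contains no point of the grid of $t$.
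\item $v$ is \emph{loose} at $t$ if $v\in B_t$ and $v$ is not captured at $t$. In this case $t=\topp(v)$.
\item $v$ is \emph{settled} at $t$ if it is captured or loose at $t$.
\item $v$ is \emph{cut} at $t$ if it is not settled at $t$ but has a neighbor that is captured at $t$. The cut is \emph{inner} if $v\in U_t$ and \emph{outer} otherwise.
\end{itemize}
Each vertex $v$ is settled at exactly one node, which is an ancestor of $\topp(v)$. A vertex that is cut at $t$ is not in $B_t$. The \emph{pieces} of $t$ are the vertex sets of the components of the subgraph induced by the vertices captured at $t$.

Write $a_t(v):=\dist^\circ(B_t,v)$. If $v$ is cut at $t$, then $a_t(v)\le\rho_t$. If the cut is outer, then also $\rho_t<a_t(v)+d(v)$. If $t'$ lies on the path between $t$ and $\topp(v)$, then every path from $B_t$ to $v$ meets $B_{t'}$, so
\begin{equation}\label{eq:monotone}
a_{t'}(v)\le a_t(v).
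\end{equation}

The next lemma is the reason for our choice of the density $f$.

\begin{lemma}\label{lem:charge}
For every vertex $v$,
\[
\E\Bigl[\sum_{t:\ v\text{ has an inner cut at }t}\rho_t\Bigr]\le2\eps\,d(v)
\qquad\text{and}\qquad
\E\Bigl[\sum_{t:\ v\text{ has an outer cut at }t}z_t\Bigr]\le12\eps\,d(v).
\]
\end{lemma}

\begin{proof}
Only the at most $h$ ancestors $t$ of $\topp(v)$ contribute. Let $\alpha_t$ be the probability that $v$ is alive at $t$. This event is independent of $(\rho_t,\varphi_t)$. Let $p_t:=\Pr[v\in U_t]$.

Fix $\rho_t$ with $v\in U_t$. The interval $I(v)$ contains a grid point with probability at most $d(v)/z_t=\eps d(v)/\rho_t\le\eps$. So $v$ is captured at $t$ with probability at least $(1-\eps)\alpha_tp_t$. Since $v$ is captured at most once,
\begin{equation}\label{eq:once}
\sum_t\alpha_tp_t\le2.
\end{equation}
The same estimate shows that $t$ contributes at most $\eps d(v)\alpha_tp_t$ to the first expectation. This proves the first bound.

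For the second bound we may assume that $d(v)>0$, and we may ignore nodes with $a_t(v)=\infty$. Let $a=a_t(v)$ and $b=a+d(v)$, so that $p_t=\Pr[\rho_t\ge b]$. Put $\psi(y):=\min\{1,(\rho_{\min}/y)^\beta\}$. Since $\psi(\rho_{\max})=1/h$, we have $\psi(b)\le p_t+1/h$. For $0<y\le b$,
\[
yf(y)\le2\beta\,\psi(y)\le2\beta\,\psi(b)\,(b/y)^\beta.
\]
The function $(b/y)^\beta$ is decreasing. So its average over $[a,b]$ is at most its average over $[0,b]$, which is $1/(1-\beta)\le2$. Hence $t$ contributes at most
\[
\frac{\alpha_t}{\eps}\int_a^byf(y)\,dy\le\frac{4\beta}{\eps}\,d(v)\,\alpha_t\Bigl(p_t+\frac1h\Bigr)
\]
to the second expectation. Sum over $t$ and use~\eqref{eq:once} and $\beta=\eps^2$.
\end{proof}

Fix for each $t$ a shortest path forest rooted at $B_t$. Each $u\in U_t$ is joined in this forest to a vertex $b(u)\in B_t$ by a path of length at most $\rho_t$, and this path lies in $U_t$.

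\begin{lemma}\label{lem:piece}
Let $K$ be a piece of $t$. Then $\dist(u,u')\le2\kappa z_t$ for all $u,u'\in K$. Moreover $K$ has exactly two colorings, and both satisfy $\chi(u)\chi(u')=\gamma(u,u')$ for all $u,u'\in K$.
\end{lemma}

\begin{proof}
As $K$ is connected, its intervals all lie between two consecutive grid points. Sort the vertices $u\in K$ into at most $\kappa$ classes, according to the vertical path of $B_t$ that contains $b(u)$. By~\eqref{eq:interval}, the intervals $I(b(u))$ all lie in one interval of length $z_t+2\rho_t$. So if $u$ and $u'$ are in the same class, the subpath from $b(u)$ to $b(u')$ has length at most $z_t+2\rho_t$. This gives $\dist(u,u')\le z_t+4\rho_t\le2z_t$. Since $K$ is connected, we can pass from any class to any other along edges between classes, visiting each class at most once. This proves the first claim.

Fix $u_0\in K$. By Lemma~\ref{lem:local}, the map $u\mapsto\gamma(u_0,u)$ is a coloring with the stated property. Its negative is the only other coloring, because $K$ is connected.
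\end{proof}

\subsection{Portals, cells and guards}

We now choose the vertices on whose labels we will condition.

Split each vertical path of $B_t$ into maximal subpaths on which $\lfloor r/\rho_{\min}\rfloor$ is constant. The first and last vertices of these subpaths are the \emph{portals} of $t$. Without its first vertex, each subpath has length less than $\rho_{\min}$. Hence every $b\in B_t$ with $d(b)\ge\rho_{\min}$ is a portal, and every vertex of $B_t$ is a portal or is at distance less than $\rho_{\min}$ from one. So each $u\in U_t$ has a portal $\pi_t(u)$ with
\begin{equation}\label{eq:portal}
\dist(\pi_t(u),u)\le a_t(u)+d(u)+\rho_{\min}\le2\rho_t.
\end{equation}

For a vertical path $P$ of $B_t$ and an integer $j$, take the vertices $b\in P$ with $\lfloor r(b)/z_t\rfloor=j$, together with all $u\in U_t$ for which $b(u)$ is one of them. If this set is nonempty, we call it a \emph{cell} of $t$ with \emph{index} $j$. The cells are connected and partition $U_t\cup B_t$. Unlike pieces, they may contain vertices that are not alive. For each cell $C$,
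\begin{equation}\label{eq:cell}
\dist(u,u')\le z_t+3\rho_t\le2z_t\qquad\text{for all }u,u'\in C\cap U_t.
\end{equation}

Form a bipartite graph between the cells of $t$ and the vertices outside $U_t\cup B_t$, in which $C$ is adjacent to $v$ if $v$ has a neighbor in $C\cap U_t$. This graph is a minor of $H$, so we can orient it with all out-degrees at most $\delta$. The out-neighbors of a cell are its \emph{guards}. If $v$ has an outer cut at $t$, then $v$ is a guard of every cell adjacent to it in this graph, with at most $\delta$ exceptions.

Let $S_t$ consist of the portals, the loose vertices and the guards of all ancestors of $t$, including $t$ itself.

\begin{lemma}\label{lem:size}
There is $\Lambda=O(\eps^{-3}h^{1+1/\eps^2})$ such that $|S_t|\le\Lambda-2$ for every node $t$ and all random choices.
\end{lemma}

\begin{proof}
All intervals lie in $[0,1/\eps]$. So a node has $O(1/(\eps\rho_{\min}))$ portals, cells and guards. A loose vertex $v$ that is not a portal has $d(v)<\rho_{\min}$, so it lies in the tube and $I(v)$ contains a grid point. Each grid point accounts for at most one such vertex on each vertical path. So there are $O(1/(\eps\rho_{\min}))$ loose vertices as well. Finally, a node has at most $h$ ancestors.
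\end{proof}

A piece $K$ of $t$ \emph{watches} the following vertices of $S_t$:
\begin{itemize}
\item the vertices $q\in S_t\cap B_t$ with $\dist^\circ(K,q)\le3\rho_t$, and
\item the guards of the cells of $t$ that meet $K$.
\end{itemize}
By~\eqref{eq:portal}, $K$ watches $\pi_t(u)$ for every $u\in K$. By~\eqref{eq:cell}, every watched vertex $q$ has $\dist^\circ(K,q)\le2z_t$, so it is joined to each vertex of $K$ by a local walk.

\section{Final algorithm}\label{sec:final}

We now choose the labels. Until the proof of Lemma~\ref{lem:round} we fix all $\rho_t$ and $\varphi_t$, and probabilities refer only to the choices below. We process the nodes from the root down, and at node $t$ we do the following.

\begin{enumerate}
\item Sample a labeling $\sigma_t$ of $S_t$ from $\mu_{S_t}$, conditioned on agreeing with the labeling sampled at the parent of $t$. Thus $\sigma_t$ has distribution $\mu_{S_t}$, and it extends $\sigma_s$ for each ancestor $s$ of $t$.
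\item Choose one uniform $\theta_t\in(0,1)$, and form the proposals of Section~\ref{sec:derived} for $S_t$, $\sigma_t$ and $\theta_t$. We denote them by $x_t^s(v)$.
\item For each vertex $v$ that is loose at $t$, put $X(v):=Y(v):=\sigma_t(v)$.
\item For each piece $K$ of $t$, take a coloring $\chi$ of $K$ that was fixed in advance, and put $X(u):=x_t^{\chi(u)}(u)$ for $u\in K$.
\item Call a piece $K$ \emph{quiet} if it has a coloring $\chi_K$ such that $\sigma_t(q)$ does not clash with $\chi_K(u)$, for all watched $q$ and all $u\in K$. If both colorings qualify, choose one by a fixed rule. For $u\in K$, put $Y(u):=|X(u)|\,\chi_K(u)$ if $K$ is quiet and $Y(u):=X(u)$ otherwise.
\end{enumerate}

By Lemma~\ref{lem:threshold}, if $v$ is settled at $t$, then the pair $(\sigma_t,X(v))$ has distribution $\mu_{S_t\cup\{v\}}$. In particular
\begin{equation}\label{eq:zero}
\Pr[Y(v)=0]=\Pr[X(v)=0]=d(v).
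\end{equation}
An edge $uv$ is a \emph{conflict} if $Y(u)Y(v)=-\gamma(uv)$. We first locate the conflicts.

\begin{lemma}\label{lem:watched}
Let $K$ be a piece of $t$, let $u\in K$, and let $q$ be a neighbor of $u$ that is watched by $K$. Then $Y(u)\sigma_t(q)\ne-\gamma(uq)$.
\end{lemma}

\begin{proof}
If $K$ is quiet, this follows from the definition, because the edge $uq$ is a local walk. Otherwise it follows from Lemma~\ref{lem:threshold}, because both proposals of $q$ equal $\sigma_t(q)$.
\end{proof}

\begin{lemma}\label{lem:conflict}
For every conflict there is a node $t$ at which one of its ends is captured and the other is cut.
\end{lemma}

\begin{proof}
Let $uv$ be a conflict, with $u$ settled at $t$ and $v$ settled at $t'$. Some bag $B_s$ contains both $u$ and $v$, and both $t$ and $t'$ are ancestors of $s$. So we may assume that $t'$ is a descendant of $t$. If $t=t'$ and one of the two vertices is loose, we may assume that $u$ is loose.

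Suppose that $u$ is loose. Then $Y(u)=\sigma_{t'}(u)$. If $v$ is also loose, there is no conflict because $\sigma_{t'}$ is valid. So $v$ lies in a piece $K$ of $t'$. Since $u\in B_t\cap B_s$, we have $u\in B_{t'}$. Also $\dist^\circ(K,u)\le d(v)\le\rho_{t'}$. Hence $K$ watches $u$, contrary to Lemma~\ref{lem:watched}.

So $u$ is captured. If $t=t'$, then $u$ and $v$ lie in the same piece. But $Y$ is valid on each piece, by Lemma~\ref{lem:threshold} or by the choice of $\chi_K$. Hence $t'\ne t$, and $v$ is cut at $t$.
\end{proof}

We say that $v$ is \emph{charged} at $t$ if it is cut at $t$ and is in a conflict with a vertex captured at $t$. Let $Z$ consist of the vertices with $Y(v)=0$ and the vertices that are charged at some node. By Lemma~\ref{lem:conflict}, $Y$ is a coloring of $H-Z$. So $Z$ is an odd cycle transversal of $H$.

It remains to bound the probability of being charged. A vertex that is cut by a thin tube may later be recolored in a much thicker one. The next lemma shows that the error is still governed by the thin tube.

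\begin{lemma}\label{lem:recolor}
If $v$ is cut at $t$, then $\Pr[Y(v)\ne X(v)]\le2\rho_t$.
\end{lemma}

\begin{proof}
Let $v$ be settled at $t'$. If $v$ is loose, there is nothing to prove. So let $v$ lie in the piece $K$, and let $q:=\pi_{t'}(v)$, which is watched by $K$. Suppose that $Y(v)\ne X(v)$. Then $K$ is quiet and $X(v)=-\chi_K(v)$. So either $\sigma_{t'}(q)=0$, or $\sigma_{t'}(q)$ clashes with $X(v)$. Both are impossible if $q=v$, since then $\sigma_{t'}(q)=X(v)\ne0$. If $q\ne v$, then by Lemma~\ref{lem:walk}, \eqref{eq:portal} and~\eqref{eq:monotone} their total probability is at most
\[
\dist^\circ(q,v)\le a_{t'}(v)+\rho_{\min}\le a_t(v)+\rho_{\min}\le2\rho_t.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:inner}
If $v$ has an inner cut at $t$, then $v$ is charged at $t$ with probability at most $8\rho_t$.
\end{lemma}

\begin{proof}
Let $q:=\pi_t(v)$ and $\xi:=\sigma_t(q)\gamma(q,v)$. Each of the three labels $x_t^1(v)$, $x_t^{-1}(v)$ and $X(v)$ has joint distribution $\mu_{\{q,v\}}$ with $\sigma_t(q)$. By Lemma~\ref{lem:walk}, each of them is nonzero and equal to $\xi$, except with probability $\dist(q,v)\le2\rho_t$. Together with Lemma~\ref{lem:recolor}, this shows that
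\[
Y(v)=x_t^1(v)=x_t^{-1}(v)=\xi\ne0
\]
except with probability $8\rho_t$.

Assume that this holds, and let $u$ be a neighbor of $v$ in a piece $K$ of $t$. If $K$ is not quiet, then $uv$ is not a conflict by Lemma~\ref{lem:threshold}, because $Y(v)$ equals both proposals of $v$. Suppose that $K$ is quiet. It watches $q$, since $\dist^\circ(K,q)\le d(u)+2\rho_t\le3\rho_t$. Hence $\chi_K(u)=\sigma_t(q)\gamma(q,u)=\xi\gamma(uv)$, and again $uv$ is not a conflict.
\end{proof}

For an outer cut, $d(v)$ may be much larger than $\rho_t$, and the previous argument would only give a bound of order $d(v)$. This is where we use quiet pieces and guards.

\begin{lemma}\label{lem:calm}
Let $C$ be a cell of $t$, let $u_0\in C\cap U_t$, and let $c:=\pi_t(u_0)$. With probability $1-O(z_t)$, we have $\sigma_t(c)\ne0$, and every piece $K$ of $t$ that meets $C$ is quiet with $\chi_K(u)=\sigma_t(c)\gamma(c,u)$ for all $u\in K$.
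\end{lemma}

\begin{proof}
We omit the subscript $t$. Let $W$ be the set of vertices that are watched by some piece that meets $C$. By~\eqref{eq:portal}, \eqref{eq:cell} and Lemma~\ref{lem:piece}, every $q\in W$ satisfies
\[
\dist^\circ(c,q)\le2\rho+2z+2\kappa z+2z\le R.
\]
So $\sigma(q)$ clashes with $\sigma(c)$ with probability at most $R$. Also $\sigma(c)=0$ with probability $d(c)\le R$. The set $W$ may be large, so we cannot simply add up these bounds.

First consider the guards in $W$. Suppose that a piece contains a vertex $u$ of $C$ and a vertex $u'$ of a cell $C'$. Then $|r(u)-r(u')|\le z$, so $|r(b(u))-r(b(u'))|\le z+2\rho<2z$. Hence the indices of $C$ and $C'$ differ by at most two. There are at most $5\kappa$ such cells $C'$, so $W$ contains at most $5\kappa\delta$ guards. The probability that one of them clashes with $c$ is at most $5\kappa\delta R$.

Next let $P$ be a vertical path of $B_t$, and let $q_1,\dots,q_m$ be the vertices of $W$ on $P$, in order. By~\eqref{eq:interval}, each $I(q_i)$ meets $[r(c)-R,r(c)+R]$. So the part of $P$ strictly between $q_1$ and $q_m$ has length at most $2R$. Consider the following events, ignoring indices that do not exist.
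\begin{itemize}
\item $\sigma(q_i)=0$ for some $1<i<m$, or $\sigma(q_i)$ clashes with $\sigma(q_{i+1})$ for some $1<i<m-1$. By Lemma~\ref{lem:walk}, applied to the subpaths of $P$, this has probability at most $2R$.
\item $\sigma(c)$ clashes with $\sigma(q_1)$, $\sigma(q_2)$ or $\sigma(q_m)$. This has probability at most $3R$.
\item $\sigma(q)=0$ for some $q\in\{q_1,q_m\}$ with $d(q)\le R$. This has probability at most $2R$.
\end{itemize}
Suppose that none of them occurs and that $\sigma(c)\ne0$. For $1<i<m$, the walk that goes from $c$ to $q_2$ along a shortest path and then to $q_i$ along $P$ has length at most $3R$. Hence $\sigma(q_i)=\sigma(c)\gamma(c,q_i)$.

In total, the following holds except with probability $(1+5\kappa\delta+7\kappa)R=O(z)$. The label $\sigma(c)$ is nonzero, no vertex of $W$ clashes with it, and every $q\in W\cap B_t$ with $d(q)\le R$ has a nonzero label. Now let $K$ be a piece that meets $C$. No watched vertex clashes with the coloring $u\mapsto\sigma(c)\gamma(c,u)$ of $K$, so $K$ is quiet. The other coloring does not qualify, because for $u\in K$ the watched portal $\pi_t(u)$ has length at most $2\rho\le R$ and hence a nonzero label.
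\end{proof}

\begin{lemma}\label{lem:outer}
If $v$ has an outer cut at $t$, then $v$ is charged at $t$ with probability $O(z_t)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:recolor} we have $Y(v)=X(v)$ except with probability $2\rho_t$. Assume that this holds. Consider a cell $C$ that contains a neighbor of $v$ captured at $t$.

Suppose that $v$ is a guard of $C$. Then $v\in S_t$, and $v$ is settled at a descendant of $t$, so $X(v)=\sigma_t(v)$. Every piece that meets $C$ watches $v$. By Lemma~\ref{lem:watched}, $v$ has no conflict with a vertex of $C$ captured at $t$.

At most $\delta$ cells $C$ remain. For each of them, let $c$ be as in Lemma~\ref{lem:calm}. We have $\dist^\circ(c,v)\le2\rho_t+2z_t\le R_t$, so $X(v)$ clashes with $\sigma_t(c)$ with probability at most $R_t$. Suppose that it does not, and that the conclusion of Lemma~\ref{lem:calm} holds. Then $Y(v)\in\{0,\sigma_t(c)\gamma(c,v)\}$, and $Y(u)\in\{0,\sigma_t(c)\gamma(c,u)\}$ for every neighbor $u\in C$ of $v$ that is captured at $t$. Since $\gamma(c,v)=\gamma(c,u)\gamma(uv)$, no such edge $uv$ is a conflict. A union bound over the at most $\delta$ cells finishes the proof.
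\end{proof}

We can now solve Problem~\ref{prob:round} for $H$.

\begin{lemma}\label{lem:round}
Over all random choices, $\Pr[v\in Z]\le(1+O(\eps))d(v)$ for every $v\in V(H)$.
\end{lemma}

\begin{proof}
Fix all $\rho_t$ and $\varphi_t$. By~\eqref{eq:zero} and Lemmas~\ref{lem:inner} and~\ref{lem:outer}, the conditional probability of $v\in Z$ is at most
\[
d(v)+\sum_{t:\ v\text{ has an inner cut at }t}8\rho_t+\sum_{t:\ v\text{ has an outer cut at }t}O(z_t).
\]
Take expectations and apply Lemma~\ref{lem:charge}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}]
Take $\Lambda$ from Lemma~\ref{lem:size}, so that $\Lambda=(\log n)^{O(1/\eps^2)}$. Compute an optimal solution $\mu$ of the relaxation and apply Lemma~\ref{lem:standard}. Let $Z^*$ be the union of $D$ and the sets $Z$ obtained for the graphs $H$ that make up $G-D$. Then $Z^*$ is an odd cycle transversal of $G$, and by Lemmas~\ref{lem:standard} and~\ref{lem:round},
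\[
\E[w(Z^*)]\le(1+O(\eps))\sum_vw(v)d(v)=(1+O(\eps))\lp_\Lambda(G,w).
\]
After dividing $\eps$ by a constant, this proves Theorem~\ref{thm:gap}.

It remains to find, for each $H$, an outcome whose weight is at most the expectation. The pair $(\rho_t,\varphi_t)$ enters the construction only through comparisons of $\rho_t$, $3\rho_t$, $jz_t$ and $\varphi_t+jz_t$ with distances and with ends of intervals. Here $j$ is an integer with $|j|=O(1/\rho_{\min})$. These comparisons divide the domain of $(\rho_t,\varphi_t)$ into $(n/\rho_{\min})^{O(1)}$ open polygons and a set of measure zero. We pick a rational point in each polygon. Given the earlier choices, there are at most $3^\Lambda$ labelings $\sigma_t$ of positive probability, and $O(n)$ intervals of values of $\theta_t$ on which the proposals are constant. So each node has at most $N=3^\Lambda(n/\rho_{\min})^{O(1)}$ outcomes, given those of its proper ancestors.

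Whether a vertex settled at $t$ belongs to $Z$ depends only on the outcomes at the ancestors of $t$. For each node $t$ and each sequence of outcomes at its proper ancestors, compute the least possible weight of the vertices of $Z$ that are settled at descendants of $t$. To do so, try every outcome at $t$ and add the values already computed for the children of $t$. There are at most $N^h=n^{O(\Lambda)}$ sequences per node. At the root we obtain a set $Z$ whose weight is at most $\E[w(Z)]$. The total running time is $n^{O(\Lambda)}$ times a polynomial in the encoding length of $w$. Since $\lp_\Lambda(G,w)\le\opt(G,w)$, Theorem~\ref{thm:main} follows.
\end{proof}

\end{document}
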